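\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\pmR}{\partial\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\uM}{\underline{M}}

\begin{document}
\title{The exact Hausdorff measure of the boundary of the range of super-Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pmR$ be the topological boundary of the range of super-Brownian motion in dimension $d=2$ or $3$, and let $d_f$ be its Hausdorff dimension, found by Hong, Mytnik and Perkins. We prove that
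\[h(r)=r^{d_f}(\log\log(1/r))^{1-d_f/d}\]
is an exact Hausdorff measure function for $\pmR$. Away from the initial support, Hausdorff $h$-measure on $\pmR$ is almost surely a deterministic positive multiple of Hong's boundary local time. The same holds for the Minkowski content, as Hong conjectured. We also prove that the local time has no zeros there in the interior of the range, which answers a question of Mytnik and Perkins.
\end{abstract}

\section{Introduction}

Throughout, $d=2$ or $3$. Let $X$ be a super-Brownian motion in $\R^d$ with log-Laplace equation $\partial_tv=\frac12\Delta v-\frac12v^2$. Its law is $\P_{X_0}$ when it starts from the finite measure $X_0$, and $\N_y$ is its canonical measure from $y$. Put $U_0=\Supp(X_0)^c$. The total occupation measure $I=\int_0^\infty X_t\,dt$ has a lower semicontinuous density $L^x$, the local time, which is continuous on $U_0$ \cite{Sug}. The range is $\mR=\Supp(I)$, and it comes with two boundaries,
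\[\pmR\subset F:=\partial\{x:L^x>0\}.\]
The relevant exponents are
\[p=\begin{cases}2\sqrt2&\text{if }d=2,\\ (1+\sqrt{17})/2&\text{if }d=3,\end{cases}\qquad \beta=p-2,\qquad d_f=d-\beta,\qquad\alpha=\frac{\beta}{4-d}.\]
Note that $0<\beta<0.83$, so that $2\beta<d$.

Mytnik and Perkins \cite{MP} found the dimension of $F$. Hong, Mytnik and Perkins \cite{HMP} showed that $\pmR$ has the same dimension, locally everywhere. Hong \cite{H} then constructed a natural measure on $\pmR$, the boundary local time. Parts (b) and (c) below are taken from \cite[Section 1.2]{H}.

\begin{theorem}[\cite{MP,HMP,H}]\label{known}
(a) $\P_{X_0}$-a.s., $\dim(U\cap\pmR)=\dim(U\cap F)=d_f$ for every open $U\subset U_0$ which meets $\pmR$.

(b) Under $\P_{X_0}$ there is a random Radon measure $\cL$ on $U_0$, with support $\pmR\cap U_0$, such that for all $\phi\in C_c(U_0)$,
\[\lambda^{1+\alpha}\int\phi(x)L^xe^{-\lambda L^x}dx\to\cL(\phi)\quad\text{in probability as }\lambda\to\infty.\]

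(c) Part (b) holds under $\N_0$ with convergence in measure, and $\N_0(\cL(dx))=c|x|^{-p}dx$ for some $c>0$. Under $\N_0$ and $\P_{\delta_0}$, $L$ is positive near the origin and $\pmR$ is a non-empty compact subset of $\R^d\setminus\{0\}$.
\end{theorem}

Our main result replaces the dimension by an exact measure function and identifies the resulting measure. Let $\cH^h$ be the Hausdorff measure associated with
\[h(r)=r^{d_f}(\log\log(1/r))^{\beta/d}\qquad(r\text{ small}).\]

\begin{theorem}\label{haus}
There is a constant $c_H\in(0,\infty)$, depending only on $d$, such that $\P_{X_0}$-a.s.
\[\cH^h(\pmR\cap A)=c_H\cL(A)\quad\text{for all Borel }A\subset U_0.\]
In particular, a.s., $0<\cH^h(U\cap\pmR)<\infty$ for every open $U$ which meets $\pmR$ and has compact closure in $U_0$.
\end{theorem}

The next theorem and Corollary~\ref{global} prove Conjectures 1, 2 and 3 of \cite{H}. The first two conjectures asked only for convergence in probability.

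\begin{theorem}\label{mink}
There are constants $c_M,c_M'\in(0,\infty)$, depending only on $d$, such that $\P_{X_0}$-a.s., for all $\phi\in C_c(U_0)$,
\begin{align*}
\lim_{\eps\downarrow0}\eps^{-\beta}\int\phi(x)1(d(x,\pmR)<\eps)\,dx&=c_M\cL(\phi),\\
\lim_{a\downarrow0}a^{-\alpha}\int\phi(x)1(0<L^x<a)\,dx&=c_M'\cL(\phi).
\end{align*}
\end{theorem}

The question whether $F=\pmR$ is left open in each of \cite{MP,HMP,H}, and the first two papers also ask whether $L$ has isolated zeros.

\begin{theorem}\label{equal}
$\P_{X_0}$-a.s., $F\cap U_0=\pmR\cap U_0$. Equivalently, $L^x>0$ at every $x\in U_0$ in the interior of $\mR$. In particular $L$ has no isolated zeros in $U_0$.
\end{theorem}

The restriction to $U_0$ is necessary: by \cite[Proposition 1.6 and Remark 1.8(b)]{MP}, $F$ and $\pmR$ can differ inside $\Supp(X_0)$. For a point source no restriction is needed.

\begin{corollary}\label{global}
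Under $\P_{\delta_0}$ and $\N_0$, Theorems~\ref{haus}--\ref{equal} hold with $\R^d$ in place of $U_0$. Thus, almost everywhere, $F=\pmR$ and
\[c_H^{-1}\cH^h(\pmR)=c_M^{-1}\lim_{\eps\downarrow0}\eps^{d_f-d}\,|\{x:d(x,\pmR)<\eps\}|=\cL(\R^d)\in(0,\infty).\]
\end{corollary}

Here is the heuristic reason for the form of $h$. Suppose that $\pmR$ is present in a positive fraction of the $\delta$-cells of a unit ball. The ball then has $\cL$-mass of order $\delta^{-d}\delta^{d_f}=\delta^{-\beta}$, and the cost should be $\exp(-C\delta^{-d})$. Among $N$ independent scales one can afford $\delta^{-d}\approx\log N$. The two propositions below make this precise.

\begin{proposition}\label{moments}
Let $K\subset U_0$ be compact. There is a $C$ such that for all $x\in K$, all small $r$ and all $n\ge1$,
\[\E_{X_0}\big(\cL(B(x,r))^n\big)\le C^nn^{n\beta/d}r^{nd_f+\beta}.\]
\end{proposition}

\begin{proposition}\label{thick}
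There is a $c_0>0$, depending only on $d$, such that for every compact $K\subset U_0$, all $x\in K$ and all small $\eps$,
\[\P_{X_0}\Big(\pmR\cap B(x,\eps)\ne\emptyset,\ \cL(\overline B(x,r))<c_0h(r)\ \ \forall r\in[\eps^{1/2},\eps^{1/4}]\Big)\le C\eps^\beta e^{-c(\log(1/\eps))^{1/4}}.\]
\end{proposition}

The earlier papers estimate the probability that one or two points are close to the boundary. Proposition~\ref{moments} needs $n$ points, with a constant growing only exponentially in $n$. We obtain this from a supermartingale (Proposition~\ref{multi}). For Proposition~\ref{thick} we steer the ancestral line of a typical boundary point along a lattice path. Theorem~\ref{mink} and the identification in Theorem~\ref{haus} both follow from a law of large numbers for local functionals of $I$ (Proposition~\ref{lln}).

Theorem~\ref{equal} is proved by a counting argument of the kind used for pivotal sites in percolation. Near a zero of $L$ inside a fully covered ball, one can open a small hole at bounded cost. The hole essentially determines its own position and scale, so there can be only finitely many such opportunities.

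Several ideas come from earlier work. Exit measures on shrinking spheres were applied to this problem in \cite{MP,HMP}. The exponent $p$ goes back to Abraham and Werner \cite{AW}, and Lemma~\ref{escape} is a non-sharp variant of their estimate with a ball in place of a point. The diffusion $Y$ of Section~\ref{sec:prel} appears in \cite{H}. The passage from estimates like Propositions~\ref{moments} and \ref{thick} to Hausdorff measure follows the classical scheme of \cite{CT,LP}, and the two-point approach to Minkowski content is in the spirit of \cite{LR}. Measure functions of the same form as $h$ were found for fractal percolation by Graf, Mauldin and Williams \cite{GMW}, and recently for SLE in \cite{OA}; see also \cite{Zh}.

Section~\ref{sec:prel} collects the tools and states the law of large numbers. Section~\ref{sec:main} derives Theorems~\ref{haus} and \ref{mink} from the three propositions. The basic upper bounds are in Section~\ref{sec:bounds}, and Theorem~\ref{equal} is proved in Section~\ref{sec:equal}. Section~\ref{sec:lln} proves the law of large numbers, and Section~\ref{sec:props} proves Propositions~\ref{moments} and \ref{thick}.

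\paragraph{Convention on Constants.} The letters $c,C$ denote positive constants which may vary. They may depend on $d$ and on data fixed in the statement being proved, such as $X_0$, a compact set, a functional or a test function. The meaning of ``small'' may depend on the same data.

\section{Exit Measures and Local Functionals}\label{sec:prel}

{\bf Notation.} $B(x,r)$ is an open ball, $B_r=B(0,r)$, $G_s^x=\{z:|z-x|>s\}$, and $|A|$ is the Lebesgue measure of $A$. A superscript $x=0$ on $G_s^x$ and on the objects attached to it is omitted. Under $P_y$, $\xi$ is a Brownian motion started at $y$.

We use the Brownian snake \cite{Leg99}, normalized as in \cite[Section 2]{HMP}. Under $\P_{X_0}$, $I$ is the sum of the occupation measures $I(W)$ of a Poisson family of snake excursions with intensity $\N_{X_0}=\int\N_yX_0(dy)$. The range of an excursion is compact and contains all its paths. By \cite[Section 2]{MP} and \cite[Theorem 1]{Isc},
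\begin{equation}\label{hit}
\N_y(L^0>0)=V(y):=\lambda_d|y|^{-2},\quad\lambda_d=2(4-d),\qquad\N_y(\mR\not\subset B(y,r))=Cr^{-2}.
\end{equation}
The measures $\N_y$ are covariant under isometries. Dilating space by $a$, occupation measures by $a^4$ and exit measures by $a^2$ carries $\N_y$ to $a^2\N_{ay}$.

Let $G$ be a ball, an annulus, or the complement of finitely many disjoint closed balls, and suppose the initial support lies in $G$. Let $X_G$ be the exit measure, $I^G$ the occupation measure of the paths which have not left $G$, and $\cE_G$ the $\sigma$-field of the snake truncated at the exit from $G$. Both $X_G$ and $I^G$ are $\cE_G$-measurable. We need three standard facts.

\medskip\noindent\emph{Special Markov property} (\cite[Corollary 2.8]{Leg95}, \cite[Section 2]{HMP}). Under $\N_y$ or $\P_{X_0}$, given $\cE_G$, the excursions $W^i$ outside $G$ form a Poisson family with intensity $\N_{X_G}$. Moreover $I=I^G+\sum_iI(W^i)$, and exit measures from larger domains are the sums of those of the $W^i$.

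\medskip\noindent\emph{Dirichlet problem} (\cite[Chapter V]{Leg99}). If $G$ is bounded and $g\ge0$ is continuous on $\partial G$, then $u(y)=\N_y(1-e^{-X_G(g)})$ solves $\Delta u=u^2$ in $G$ with boundary values $g$.

\medskip\noindent\emph{Palm formula} (see \cite[Section 4.1]{DP}, \cite{SV}). Let $\tau$ be the exit time of $\xi$ from $G$. Given $\xi$, let $(W_i)$ be a Poisson family with intensity $\int_0^\tau\N_{\xi_t}dt$. For measurable $f\ge0$,
\begin{equation}\label{palm}
\N_y\big(X_G(1)f(I^G,X_G)\big)=E_y\Big(1(\tau<\infty)f\Big(\sum_iI^G(W_i),\sum_iX_G(W_i)\Big)\Big).
\end{equation}
For the normalization, take $f=e^{-I^G(g_1)-X_G(g_2)}$ and $u(z)=\N_z(1-f)$. Dynkin's equation \cite{Dyn} reads
\[u(y)+\tfrac12E_y\int_0^\tau u(\xi_t)^2dt=E_y\Big(\int_0^\tau g_1(\xi_t)dt+g_2(\xi_\tau)1(\tau<\infty)\Big).\]
Adding a constant to $g_2$ and differentiating shows that the left side of \eqref{palm} is $E_y(e^{-\int_0^\tau u(\xi_t)dt};\tau<\infty)$, which is also the right side. These $f$ determine both measures.

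\medskip
For $G=G_s^x$ we write
\[\cE_s^x=\cE_G,\qquad Z_s^x=s^{-2}X_G(1),\qquad\mR_s^x=\Supp(I-I^G).\]
By \eqref{hit}, the conditional probability of $\{L^0=0\}$ given $\cE_s$ is $e^{-\lambda_dZ_s}$. Hence
\begin{equation}\label{fixed}
\N_z(1-e^{-\lambda_dZ_s})=V(z)\quad\text{for }|z|>s.
\end{equation}

Let $Y$ solve $dY_t=d\xi_t-pY_t|Y_t|^{-2}dt$, and let $\tau_r$ be its hitting time of $\partial B_r$. Put $\theta=2p+2-d>4$. The generator of $Y$ maps $|z|^a$ to $\frac12a(a-\theta)|z|^{a-2}$. Taking $a=2,\theta,-\beta$ gives, for $r<|Y_0|<R$,
\begin{equation}\label{bessel}
E\tau_r\le\frac{|Y_0|^2}{\theta-2},\qquad P(\tau_R<\tau_r)\le\Big(\frac{|Y_0|}R\Big)^\theta,\qquad E\int_0^{\tau_r}|Y_t|^{-p}dt\le Cr^{-\beta}.
\end{equation}
Fix $s$ and set $\hat\N_z=e^{-\lambda_dZ_s}\N_z$. Under $Q_y$, run $Y$ from $y$ until $\tau_s$. Given $Y$, take a Poisson family of \emph{subtrees} $(t,W)$ with intensity $dt\,\hat\N_{Y_t}(dW)$, and an independent Poisson family of \emph{initial} excursions with intensity $\hat\N_{X_0}$. Let $\hat I$ be the sum of $I^{G_s}(W)$ over both families.

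\begin{lemma}\label{spine}
For $|y|>s$, $\N_y(Z_se^{-\lambda_dZ_s})=s^\beta|y|^{-p}$. If $\Supp(X_0)\subset G_s$ and $f\ge0$ is measurable, then
\[\E_{X_0}\big(Z_se^{-\lambda_dZ_s}f(I^{G_s})\big)=s^\beta e^{-X_0(V)}\int|y|^{-p}Q_y(f(\hat I))\,X_0(dy).\]
\end{lemma}
\begin{proof}
Apply \eqref{palm}; under $\P_{X_0}$, Mecke's formula adds an independent Poisson family with intensity $\N_{X_0}$. By \eqref{fixed}, the weight $e^{-\lambda_dZ_s}$ changes $\N$ to $\hat\N$ in the intensities and produces the factor $\exp(-\int_0^\tau V(\xi_t)dt)$. Under $\P_{X_0}$ it also produces $e^{-X_0(V)}$.

Since $p(p+2-d)=2\lambda_d$, the process $|\xi_t|^{-p}\exp(-\int_0^tV(\xi_u)du)$ stopped at $\tau$ is a bounded martingale, and it tends to $0$ on $\{\tau=\infty\}$. By Girsanov's theorem, $1(\tau<\infty)\exp(-\int_0^\tau V(\xi_t)dt)P_y$ is $(s/|y|)^p$ times the law of $Y$ up to $\tau_s$.
\end{proof}

For a finite measure $m$ on $B_1$, define
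\[\ell(m)=\inf\{m(B)/|B|:B\subset B_1\text{ an open ball}\},\qquad\Theta(m)=1(m\ne0)e^{-\ell(m)}.\]
The functional $\ell$ is superadditive. It equals the infimum of the density when the latter is continuous. Call a Borel functional $\Phi(m)$ \emph{admissible} if it is invariant under $O(d)$ and $|\Phi|\le C\Theta$. Let $I_{x,\eps}$ be the measure $A\mapsto\eps^{-4}I(x+\eps A)$ on $B_1$, which has density $\eps^{d-4}L^{x+\eps z}$. Define $I^G_{x,\eps}$ likewise, and write $\Phi_{x,\eps}=\Phi(I_{x,\eps})$. Both $\ell_{x,\eps}$ and $-\Theta_{x,\eps}$ increase as $\eps$ decreases, and
\begin{equation}\label{near}
1(\pmR\cap B(x,\eps)\ne\emptyset)\le\Theta_{x,\eps}.
\end{equation}
Measurability of the functionals we use is checked in the Appendix.

\begin{proposition}\label{lln}
Let $\Phi$ be admissible and let $e_1$ be a unit vector.

(a) The limit $c_\Phi=\lim_{\eps\downarrow0}\eps^{-\beta}\N_{e_1}(\Phi_{0,\eps})$ exists. It is positive if $\Phi\ge0$ and $\N_y(\Phi_{0,1})>0$ for some $|y|>1$.

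(b) There are $c_*,\eta>0$, depending only on $d$, such that for $\phi\in C_c(U_0)$ and small $\eps$,
\[\E_{X_0}\Big(\Big(\eps^{-\beta}\int\phi(x)\Phi_{x,\eps}\,dx-c_*c_\Phi\cL(\phi)\Big)^2\Big)\le C\eps^\eta.\]
\end{proposition}

\section{Proof of Theorems~\ref{haus} and \ref{mink}}\label{sec:main}

Here we assume Propositions~\ref{moments}, \ref{thick} and \ref{lln}. Theorem~\ref{mink} uses only Proposition~\ref{lln}, so it is available in the proofs of the other two. Let $\partial_m$ be the boundary of $\Supp(m)$ relative to $B_1$, and let $D(m)=\liminf_{r\downarrow0}m(B_r)/|B_r|\ge\ell(m)$.

\begin{proof}[Proof of Theorem~\ref{mink}]
The functionals $\Phi=1(\partial_m\ne\emptyset)$ and $\Phi'=1(0<D(m)<1)$ are admissible, and for $x\in U_0$,
\[\Phi_{x,\eps}=1(d(x,\pmR)<\eps),\qquad\Phi'_{x,\eps}=1(0<L^x<\eps^{4-d}).\]
Under $\N_0$, some ball whose closure avoids $0$ meets $\pmR$ with positive measure. So $c_\Phi>0$ by scaling and Proposition~\ref{lln}(a). Also $c_{\Phi'}>0$, because $\N_{e_1}(0<L^0\le a)\ge ca^\alpha$ for $a\le1$ by \cite[Theorem 1.3(d)]{MP}.

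Fix $\phi\ge0$. Proposition~\ref{lln}(b) and Borel--Cantelli give both limits a.s.\ along $\eps_k=e^{-\sqrt k}$, with $a=\eps_k^{4-d}$. The integrals are monotone in $\eps$ and $\eps_{k+1}/\eps_k\to1$, so the full limits exist. A countable convergence-determining family of $\phi$ completes the proof.
\end{proof}

Statements of this kind transfer to $\N_0$. Let $U$ be bounded and open with $0\notin\overline U$. Under $\P_{\delta_0}$ there is positive probability that exactly one excursion meets $U$. Given this event, $I|_U$ has law $\N_0(\cdot\mid I(U)>0)$. Since $\cL|_U$ is determined by $I|_U$, Theorem~\ref{mink} holds $\N_0$-a.e.\ on $\R^d\setminus\{0\}$.

Let $\uM(E)=\liminf_{\eps\downarrow0}\eps^{-\beta}|\{x:d(x,E)<\eps\}|$ be the lower Minkowski content. It is monotone, homogeneous of degree $d_f$, and superadditive on sets at positive distance. Under $\P_{X_0}$ or $\N_0$, for open $A$ with compact closure away from the initial support,
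\begin{equation}\label{content}
c_M\cL(A)\le\uM(\pmR\cap A)\le c_M\cL(\overline A).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{haus}]
Write $\cH=\cH^h(\pmR\cap\cdot)$ and fix a compact $K\subset U_0$.

\emph{Step 1: lower bound.} Let $r_k=2^{-k}$ and $E_k=\{z\in K:\cL(B(z,r_k))>Mh(r_k)\}$. Cover $K$ by at most $Cr_k^{-d}$ balls $B(x,r_k)$ with $x\in K$. For every $n$,
\[\cL(E_k)\le\sum_x\frac{\cL(B(x,2r_k))^{n+1}}{(Mh(r_k))^n}.\]
Take $n=\lceil\log k\rceil$. By Proposition~\ref{moments} and $d_f+\beta=d$, we get $\E_{X_0}\cL(E_k)\le C(C/M)^n$. This is summable in $k$ for $M$ large. Hence a.s.\ $\limsup_{r\downarrow0}\cL(B(z,r))/h(r)\le CM$ for $\cL$-a.e.\ $z\in K$. As $\cL$ is carried by $\pmR$, the density theorem of \cite{RT} gives $\cH(K)\ge c\cL(K)$ a.s.

\emph{Step 2: upper bound.} Cover $K$ by at most $C\eps^{-d}$ balls $B(x,\eps)$ with $x\in K$. Call $x$ good if $\cL(\overline B(x,r))\ge c_0h(r)$ for some $r=r(x)\in[\eps^{1/2},\eps^{1/4}]$. Among the balls $\overline B(x,r(x))$ choose disjoint ones, with radii $r_i$, whose triples cover them all. Then
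\[\sum_ih(6r_i)\le C\cL(\{z:d(z,K)\le\eps^{1/4}\}),\]
with $C$ depending only on $d$. Let $N_\eps$ be the number of remaining $x$ for which $B(x,\eps)$ meets $\pmR$. Proposition~\ref{thick} gives $h(2\eps)\E_{X_0}N_\eps\to0$. Letting $\eps\to0$ along a fast sequence, we obtain
\begin{equation}\label{upper}
\cH(K)\le C\cL(K)\quad\text{a.s.}
\end{equation}
In particular $\cH$ is a Radon measure on $U_0$.

\emph{Step 3: identification.} The functional $\Phi^M(m)=\cH^h(\partial_m)\wedge M$ is admissible. Since $h$ is regularly varying of index $d_f$,
\[\Phi^M_{x,\eps}=\big(\eps^{-d_f}\cH(B(x,\eps))\big)\wedge M.\]
By \eqref{upper} and Proposition~\ref{moments} with $n=2$, uniformly for $x$ in compact subsets of $U_0$,
\[\E_{X_0}\big(\eps^{-d_f}\cH(B(x,\eps))-\Phi^M_{x,\eps}\big)\le M^{-1}\eps^{-2d_f}\E_{X_0}\big(\cH(B(x,\eps))^2\big)\le C\eps^\beta/M.\]
For $\phi\in C_c(U_0)$ we have $\eps^{-d}\int\phi(x)\cH(B(x,\eps))dx\to|B_1|\cH(\phi)$ a.s. Proposition~\ref{lln} and Fatou's lemma therefore give
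\[\E_{X_0}\big|\,|B_1|\cH(\phi)-c_*c_{\Phi^M}\cL(\phi)\big|\le C/M.\]
The constants $c_{\Phi^M}$ increase with $M$ and do not depend on $X_0$. They are bounded: take $X_0=\delta_0$ and $\phi\ge0$ with $\E_{\delta_0}\cL(\phi)>0$. Letting $M\to\infty$ gives $\cH=c_H\cL$ with $c_H<\infty$, and $c_H>0$ by Step 1. The last assertion of the theorem follows from the support property in Theorem~\ref{known}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{global}]
Theorems~\ref{haus} and \ref{equal} transfer to $\N_0$ on $\R^d\setminus\{0\}$ as above. By Theorem~\ref{known}(c), $L$ is bounded below near $0$ and $\mR$ is compact. So for small $\eps$ and $a$, all the sets in the three theorems lie in a random compact subset of $\R^d\setminus\{0\}$.
\end{proof}

\section{Upper Bounds on Exit Measure Probabilities}\label{sec:bounds}

\subsection{A Boundary Value Problem in an Annulus}

For $R=\infty$, estimates of the following type are in \cite[Section 4]{HMP}. We need them uniformly in the outer radius.

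\begin{lemma}\label{ode}
Let $0<c<\lambda_d$. There are $\eta,C>0$, depending only on $c$ and $d$, with the following property. If $0<s<R\le\infty$, $A=\{s<|z|<R\}$ and $Z=s^{-2}X_A(\partial B_s)$, then

(a) $\N_y(1-e^{-cZ})\ge V(y)(1-(s/|y|)^\eta)-\lambda_dR^{-2}$ for $y\in A$;

(b) $\N_y(e^{-cZ};Z>0)\le Cs^\beta|y|^{-p}$ for $2s\le|y|<R$.
\end{lemma}
\begin{proof}
The range is bounded, so the case $R=\infty$ follows by letting $R\to\infty$ and using monotone convergence in (a) and Fatou's lemma in (b). Assume $R<\infty$ and write $r=|y|$. The radial function $u_c(y)=\N_y(1-e^{-cZ})$ solves $\Delta u=u^2$, with boundary values $cs^{-2}$ at $r=s$ and $0$ at $r=R$.

(a) Put $a=1-c/\lambda_d$, $g=a(s/r)^\eta$ and $v=V(1-g)$. Choose $\eta>0$ with $(2+\eta)(4+\eta-d)\le\lambda_d(2-a)$. Then
\[\Delta v=V^2\big(1-\lambda_d^{-1}(2+\eta)(4+\eta-d)g\big)\ge V^2(1-g)^2=v^2.\]
The function $v-\lambda_dR^{-2}-u_c$ is non-positive on $\partial A$. At a positive interior maximum we would have $v>u_c$ and so $\Delta(v-u_c)>0$, which is impossible.

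(b) Let $c'>c$ and $w=u_{c'}-u_c$, which is positive in $A$. Then $\Delta w=(u_c+u_{c'})w\ge2u_cw$. Since $w$ is subharmonic and vanishes at $r=R$, it is non-increasing in $r$. Set $t=\log r$, $T=\log R$ and $f(t)=e^{pt}w(e^t)$. By (a),
\[f''-\theta f'=\big(r^2(u_c+u_{c'})-2\lambda_d\big)f\ge-qf,\qquad q(t)=2\lambda_d\big((s/r)^\eta+(r/R)^2\big).\]
We have $f'(T)\le0$, and $f(t')\le e^{p(t'-t)}f(t)$ for $t'\ge t$. Integrating $(e^{-\theta t}f')'$ over $[t,T]$ gives
\[\frac{f'(t)}{f(t)}\le\int_t^Te^{-(\theta-p)(t'-t)}q(t')\,dt'.\]
Now $\theta>p$ and $\int_{\log s}^Tq\le C$. Hence $f(t)\le Cf(\log2s)$ for $t\ge\log2s$. By \eqref{hit}, $w(2s)\le Cs^{-2}$, so $w(y)\le Cs^\beta|y|^{-p}$ uniformly in $c'$. Let $c'\to\infty$.
\end{proof}

Part (b) implies $\N_y(Z^ke^{-cZ})\le C_{k,c}s^\beta|y|^{-p}$ for all $k,c>0$. The function $1(z>0)e^{-cz}$ is subadditive, so we may sum over excursions. For $x$ in a compact subset of $U_0$ and small $s$, this gives
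\begin{equation}\label{Zbound}
\E_{X_0}\big((Z_s^x)^ke^{-cZ_s^x}\big)\le C_{k,c}s^\beta.
\end{equation}

\subsection{One Ball}

Fix $\Lambda\ge4$, depending only on $d$, such that
\begin{equation}\label{Lambda}
\N_z\big(1-e^{-\ell_{0,1}};\ \mR\subset B_{\Lambda|z|}\big)\ge\tfrac32|z|^{-2}\quad\text{for all }|z|\ge\Lambda.
\end{equation}
Such a $\Lambda$ exists. By scaling, $|z|^2$ times the left side is at least $\N_{e_1}(1-e^{-\ell_{0,1/\Lambda}};\mR\subset B_\Lambda)$. As $\Lambda\to\infty$, continuity of $L$ shows that this increases to $\N_{e_1}(L^0>0)=\lambda_d\ge2$.

The important feature of the next bound is that its exponent exceeds $d$.

\begin{lemma}\label{escape}
If $|y|\le\Lambda$ and $\rho\ge2\Lambda$, then $\N_y(e^{-\ell_{0,1}};\mR\not\subset B_\rho)\le C\rho^{-13/4}$.
\end{lemma}
\begin{proof}
By \eqref{hit} we may assume $\rho>4\Lambda^2$. Let $G=B_{\rho/2}$. Given $\cE_G$, the probability that $\mR\not\subset B_\rho$ is at most $C\rho^{-2}X_G(1)$. Also $\ell_{0,1}\ge\ell(I^G_{0,1})$. By \eqref{palm} and superadditivity of $\ell$, the quantity to be bounded is at most
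\[C\rho^{-2}E_y\exp\Big(-\int_0^\tau u(\xi_t)dt\Big),\qquad u(z)=\N_z\big(1-e^{-\ell(I^G_{0,1})}\big).\]
By \eqref{Lambda}, $u(z)\ge\frac32|z|^{-2}$ for $\Lambda\le|z|\le\rho/(2\Lambda)$. Let $\gamma>0>-\gamma'$ be the roots of $a(a+d-2)=3$, and note that $\gamma>5/4$. Define
\[f(r)=1\ \ (r\le\Lambda),\qquad f(r)=\frac{\gamma'(r/\Lambda)^\gamma+\gamma(r/\Lambda)^{-\gamma'}}{\gamma+\gamma'}\ \ (r>\Lambda).\]
Then $f$ is $C^1$ and piecewise $C^2$, and $\frac12\Delta f=\frac32r^{-2}1(r>\Lambda)f$. Optional stopping at radius $\rho/(2\Lambda)$ bounds the expectation by $1/f(\rho/(2\Lambda))\le C\rho^{-5/4}$.
\end{proof}

\begin{lemma}\label{cond}
Suppose $\overline B(x,s)$ is disjoint from the initial support, $\eps\le s/\Lambda$ and $\rho\ge2s$. Write $Z=Z_s^x$. Under $\P_{X_0}$ or $\N_y$,

(a) $\E(e^{-\ell_{x,\eps}}\mid\cE_s^x)\le e^{-3Z/2}$;

(b) $\E(\Theta_{x,\eps}\mid\cE_s^x)\le CZe^{-3Z/2}$;

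(c) $\E(e^{-\ell_{x,\eps}};\ \mR_s^x\not\subset\overline B(x,\rho)\mid\cE_s^x)\le C(s/\rho)^{13/4}Ze^{-3Z/2}$.
\end{lemma}
\begin{proof}
By monotonicity and scaling take $x=0$, $\eps=1$ and $s=\Lambda$. The excursions outside $G_s$ are Poisson, with starting measure of mass $\Lambda^2Z$ on $\partial B_\Lambda$. Part (a) follows from superadditivity of $\ell$ and \eqref{Lambda}. In (b), some excursion must meet $B_1$, and in (c) some excursion must leave $B_\rho$. Single it out by Mecke's formula and apply (a) to the others. Its own contribution is bounded by \eqref{hit} in (b) and by Lemma~\ref{escape} in (c).
\end{proof}

\begin{lemma}\label{one}
(a) $\N_y(\Theta_{0,\eps})\le C\eps^\beta|y|^{-p}$ for $|y|\ge2\eps$.

(b) If $R\ge2\Lambda^2\eps$ and $|y|=R/\Lambda$, then
\[\N_y\big(\Theta(I^{B_R}_{0,\eps})\big)\le C(\eps/R)^\beta\,\N_y\big(I^{B_R}(B_\eps)>0\big).\]
\end{lemma}
\begin{proof}
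(a) Use \eqref{hit} if $|y|<2\Lambda\eps$. Otherwise use Lemmas~\ref{cond}(b) and \ref{ode}(b) with $s=\Lambda\eps$.

(b) Let $s=\Lambda\eps$, and let $A$ and $Z$ be as in Lemma~\ref{ode}. On $B_\eps$, the measure $I^{B_R}$ is the sum of $I^{B_R}(W^i)$ over the excursions outside $A$ which start on $\partial B_s$. Applied to these, \eqref{Lambda} involves only excursions contained in $B_{\Lambda s}\subset B_R$. So the proof of Lemma~\ref{cond}(b) applies and gives the conditional bound $CZe^{-3Z/2}$. By Lemma~\ref{ode}(b), the left side is at most $C\eps^\beta|y|^{-p}$. Finally $\N_y(I^{B_R}(B_\eps)>0)\ge\frac32|y|^{-2}$, by \eqref{Lambda} and scaling.
\end{proof}

\subsection{Several Balls}

\begin{proposition}\label{multi}
There is a $C$, depending only on $d$, such that if the closed balls $\overline B(x_i,\rho_i)$, $1\le i\le n$, are disjoint from each other and from $\Supp(X_0)$, then for all $\eps>0$,
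\[\E_{X_0}\Big(\prod_{i=1}^n\Theta_{x_i,\eps}\Big)\le\prod_{i=1}^nC(\eps/\rho_i)^\beta.\]
\end{proposition}
\begin{proof}
Since $\Theta\le1$, we may discard the indices with $\rho_i<2\Lambda^2\eps$. Let $D_i=B(x_i,\rho_i)$, and let $G$ be the complement of $\bigcup_i\overline B(x_i,\rho_i/\Lambda)$.

We explore in stages, using the special Markov property at each step. Put $\mu_1=X_G$. At stage $k$ we have a Poisson family of excursions with intensity $\N_{\mu_k}$. Those starting from the $i$th inner sphere are truncated at their exit from $D_i$. Let $J_{i,k}$ be their total truncated occupation measure. The excursions issued from the resulting exit measures are then truncated at their exit from $G$, and their total exit measure is $\mu_{k+1}$. A continuous path makes only finitely many crossings between the spheres. Hence $I=\sum_kJ_{i,k}$ on $B(x_i,\eps)$. Given the earlier stages, the measures $J_{1,k},\dots,J_{n,k}$ are independent.

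Consider an excursion from the $i$th inner sphere, truncated at its exit from $D_i$ and conditioned to charge $B(x_i,\eps)$. Let $q_i$ be the mean of $\Theta$ for its occupation measure, rescaled around $x_i$. By rotation invariance $q_i$ does not depend on the starting point, and $q_i\le C(\eps/\rho_i)^\beta$ by Lemma~\ref{one}(b).

Let $k_i\le\infty$ be the first $k$ with $J_{i,k}(B(x_i,\eps))>0$, and define
\[M_k^i=q_i\ \ \text{for }0\le k<k_i,\qquad M_k^i=\Theta\big((J_{i,k_i})_{x_i,\eps}\big)\ \ \text{for }k\ge k_i.\]
Adding mass to a non-zero measure decreases $\Theta$. So, given the earlier stages and $k_i=k$, the mean of $M_k^i$ is at most that for a single charging excursion, which is $q_i$. Thus each $M^i$ is a supermartingale. By conditional independence, so is $\prod_iM^i$. Finally $\Theta_{x_i,\eps}\le\lim_kM_k^i$, the left side being $0$ if $k_i=\infty$. Fatou's lemma gives the bound $\prod_iq_i$.
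\end{proof}

\section{Proof of Theorem~\ref{equal}}\label{sec:equal}

A point of $U_0\cap F\setminus\pmR$ is a zero of $L$ in the interior of $\mR$. Fix a ball $O$ with $\overline O\subset U_0$, and let $O'$ be the concentric ball of half the radius. By countability it suffices to prove
\begin{equation}\label{goal}
\P_{X_0}(O\subset\mR,\ L\text{ has a zero in }O')=0.
\end{equation}
Let $s_k=b^{-k}$, where $b\ge4$ is fixed below. We consider only $k$ so large that $B(x,2s_k)\subset O$ for all $x\in O'$. Let $\cX_k$ be a maximal $(s_k/\Lambda)$-separated subset of $O'$. For $x\in\cX_k$ put
\[A(k,x)=\{Z_{s_k}^x\le M,\ L\text{ has a zero in }B(x,s_k/\Lambda)\}.\]
Then \eqref{goal} follows from the next two lemmas and Borel--Cantelli.

\begin{lemma}\label{often}
For suitable $b$ and $M$, a.s.\ on the event that $L$ has a zero in $O'$, infinitely many of the events $A(k,x)$ occur.
\end{lemma}
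\begin{proof}
A \emph{chain} is a sequence $x_k\in\cX_k$, $m\le k\le n$, with $|x_k-x_{k+1}|\le2s_k/\Lambda$. There are at most $|\cX_m|C_b^{n-m}$ chains, where $|\cX_m|$ is the cardinality. Fix one, and write $Z_k=Z_{s_k}^{x_k}$ and $\cE_k=\cE_{s_k}^{x_k}$.

The balls $B(x_k,s_k)$ are nested. For $y\in\partial B(x_k,s_k)$ we have $s_k/2\le|y-x_{k+1}|\le3s_k/2$. Lemma~\ref{ode}(a) with $c=1/4$ gives
\[\N_y(1-e^{-Z_{k+1}/4})\ge\tfrac49\lambda_d(1-(2/b)^\eta)s_k^{-2}\ge\tfrac12s_k^{-2},\]
provided $b$ is large. Fix such a $b$. Then $\E(e^{-Z_{k+1}/4}\mid\cE_k)\le e^{-Z_k/2}$, and by induction
\[\E_{X_0}\exp\Big(\frac14\sum_{k=m}^{n-1}Z_k-\frac14Z_n\Big)\le1.\]
By Lemma~\ref{cond}(a), the conditional probability given $\cE_n$ of a zero in $B(x_n,s_n/\Lambda)$ is at most $e^{-Z_n/4}$. So the probability that there is such a zero and that $Z_k>M$ for all $m\le k<n$ is at most $e^{-M(n-m)/4}$. Choose $M$ with $C_be^{-M/4}<1$, sum over chains and let $n\to\infty$.

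Now let $z\in O'$ be a zero, and pick $x_k\in\cX_k$ with $|x_k-z|<s_k/\Lambda$. These points form chains. By the above, a.s., for every $m$ there is a $k\ge m$ with $Z_{s_k}^{x_k}\le M$.
\end{proof}

\begin{lemma}\label{count}
$\sum_k\sum_{x\in\cX_k}\P_{X_0}(A(k,x),\ O\subset\mR)<\infty$.
\end{lemma}
\begin{proof}
Fix $k$ and $x$, and write $s=s_k$ and $G=G_s^x$. For $j\ge1$ define the $\cE_G$-measurable event
\[C_j(k,x)=\{Z_s^x\le M,\ O\setminus\Supp(I^G)\subset\overline B(x,2^js)\}.\]
Suppose that $A(k,x)$ holds and $O\subset\mR$. Let $j\ge1$ be minimal with $\mR_s^x\subset\overline B(x,2^js)$. Since $\mR=\Supp(I^G)\cup\mR_s^x$, the event $C_j(k,x)$ holds. Also $\ell_{x,s/\Lambda}=0$. Lemma~\ref{cond}(c), used for $j\ge2$, therefore gives
\begin{equation}\label{c1}
\P_{X_0}(A(k,x),\ O\subset\mR)\le C\sum_{j\ge1}2^{-13j/4}\,\P_{X_0}(C_j(k,x)).
\end{equation}

Let $H=O\setminus\mR$. On $C_j(k,x)$, with conditional probability at least $e^{-CM}$ given $\cE_G$, no excursion outside $G$ meets $B(x,s/2)$. In that case
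\begin{equation}\label{c2}
B(x,s_k/2)\subset H\subset\overline B(x,2^js_k).
\end{equation}
So $\P_{X_0}(C_j(k,x))$ is at most $e^{CM}$ times the probability of \eqref{c2}.

For a given set $H$ and given $j$, we count the pairs $(k,x)$ satisfying \eqref{c2}. They have $s_k\le\operatorname{diam}H\le2^{j+1}s_k$, which leaves at most $j+2$ values of $k$. For each of these, $x$ is within $2^js_k$ of a fixed point of $H$, which leaves at most $C2^{jd}$ values of $x$. Hence
\[\sum_{k,x}\P_{X_0}(C_j(k,x))\le C(j+2)2^{jd}.\]
Insert this in \eqref{c1} and use $d<13/4$.
\end{proof}

\section{A Law of Large Numbers for Local Functionals}\label{sec:lln}

This section proves Proposition~\ref{lln}. We may assume $|\Phi|\le\Theta$.

\begin{lemma}\label{asymp}
Proposition~\ref{lln}(a) holds. Moreover, if $\nu$ is a finite measure on $\partial B_s$, $z=s^{-2}\nu(1)$ and $\eps/s$ is small, then
\begin{equation}\label{sharp}
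\big|\E_\nu\Phi_{0,\eps}-c_\Phi(\eps/s)^\beta ze^{-\lambda_dz}\big|\le C(\eps/s)^{2\beta}ze^{-z}.
\end{equation}
\end{lemma}
\begin{proof}
By scaling it is enough to prove \eqref{sharp} for $s=1$. Put
\[n(\eps)=\N_{e_1}(\Phi_{0,\eps}),\qquad a=\N_{e_1}(I(B_\eps)>0),\qquad b=\N_{e_1}(\Theta_{0,\eps}).\]
These do not depend on the unit vector $e_1$. We have $|n(\eps)|\le b\le C\eps^\beta$. Also $0\le a-\lambda_d\le b$, since $\Theta_{0,\eps}=1$ on $\{I(B_\eps)>0,\ L^0=0\}$.

Under $\P_\nu$ the number of excursions charging $B_\eps$ is Poisson with mean $za$. For non-zero measures $m_i$ we have $\Theta(\sum m_i)\le\prod\Theta(m_i)$. Therefore
\[\big|\E_\nu\Phi_{0,\eps}-n(\eps)ze^{-az}\big|\le e^{-az}\sum_{k\ge2}\frac{(zb)^k}{k!}\le(zb)^2e^{-(\lambda_d-b)z}.\]
Once $\eps$ is so small that $b\le1/2$, it follows that
\begin{equation}\label{pre}
\big|\E_\nu\Phi_{0,\eps}-n(\eps)ze^{-\lambda_dz}\big|\le C\eps^{2\beta}ze^{-z}.
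\end{equation}

For $t\le1/2$, condition on $\cE_t$ under $\N_{e_1}$ and apply the rescaled form of \eqref{pre}. By Lemmas~\ref{spine} and \ref{ode}(b),
\[|n(t\eps)-t^\beta n(\eps)|\le C\eps^{2\beta}\,\N_{e_1}(Z_te^{-Z_t})\le C\eps^{2\beta}t^\beta.\]
So $\eps^{-\beta}n(\eps)$ converges to a limit $c_\Phi$, with error at most $C\eps^\beta$. Now \eqref{pre} gives \eqref{sharp}.

Suppose $\Phi\ge0$ and $\N_y(\Phi_{0,1})>0$ with $|y|>1$. Let $t=|y|\eps$. Keeping only the event that exactly one excursion outside $G_t$ charges $B_\eps$, we get $n(\eps)\ge c\,\N_{e_1}(Z_te^{-CZ_t})$. By Lemma~\ref{spine}, $t^{-\beta}Z_te^{-\lambda_dZ_t}\N_{e_1}$ is a probability. Under it $Z_t$ has bounded mean, by Lemma~\ref{ode}(b). Jensen's inequality gives $n(\eps)\ge ct^\beta$, so $c_\Phi>0$.
\end{proof}

Fix $\phi\in C_c(U_0)$ and write $\Gamma_\eps(\Phi)=\eps^{-\beta}\int\phi(x)\Phi_{x,\eps}dx$.

\begin{lemma}\label{var}
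There is an $\eta=\eta(d)>0$ such that if $c_\Phi=0$, then $\E_{X_0}(\Gamma_\eps(\Phi)^2)\le C\eps^\eta$ for small $\eps$.
\end{lemma}
\begin{proof}
Let $x_1,x_2\in\Supp(\phi)$ and $\rho=|x_1-x_2|$. Write $\Phi_i=\Phi_{x_i,\eps}$ and $\Theta_i=\Theta_{x_i,\eps}$.

If $0<\rho\le\eps^{1/100}$, Proposition~\ref{multi} gives $\E|\Phi_1\Phi_2|\le C(\eps/\rho)^{2\beta}$. These pairs contribute at most $C\eps^{(d-2\beta)/100}$ to the second moment.

Suppose $\rho>\eps^{1/100}$. Put $s=\eps^{9/20}$, $G=G_s^{x_1}$, $Z=Z_s^{x_1}$ and $E=\{\mR_s^{x_1}\not\subset\overline B(x_1,\rho/2)\}$. Let $\Phi_2^G$ and $\Theta_2^G$ be computed from $I^G$ in place of $I$. They are $\cE_G$-measurable, and they agree with $\Phi_2$ and $\Theta_2$ off $E$. By \eqref{sharp} with $c_\Phi=0$,
\[|\E(\Phi_1\Phi_2)|\le C(\eps/s)^{2\beta}\,\E(Ze^{-Z}\Theta_2^G)+2\E(\Theta_1;E).\]
By \eqref{hit}, $\P(E^c\mid\cE_G)\ge\exp(-CZs^2\rho^{-2})\ge e^{-Z/2}$ for small $\eps$. Hence, using Proposition~\ref{multi} with $n=1$,
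\[\E(Ze^{-Z}\Theta_2^G)\le\E(Ze^{-Z/2}\Theta_2^G;E^c)\le\E\Theta_2\le C\eps^\beta.\]
So the first term is at most $C\eps^{2\beta+\beta/10}$. By Lemma~\ref{cond}(c) and \eqref{Zbound}, the second is at most
\[Cs^\beta(s/\rho)^{13/4}\le C\eps^{0.45\beta+1.43}\le C\eps^{2\beta+0.1},\]
because $\beta<0.83$. Multiply by $\eps^{-2\beta}$ and integrate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lln}(b)]
Let $\Psi(m)=2D(m)e^{-2D(m)}$, with value $0$ if $D(m)=\infty$. This is admissible, and $c_\Psi>0$ by part (a). Theorem~\ref{known}(b) with $\lambda=2\eps^{d-4}$ says that $\Gamma_\eps(\Psi)\to2^{-\alpha}\cL(\phi)$ in probability.

Define $\Psi'$ by $\Psi'_{x,\eps}=2^\beta\Psi_{x,\eps/2}$. It is admissible since $\Theta_{x,\eps/2}\le\Theta_{x,\eps}$, and $c_{\Psi'}=c_\Psi$. Lemma~\ref{var} applied to $\Psi-\Psi'$ gives
\[\|\Gamma_\eps(\Psi)-\Gamma_{\eps/2}(\Psi)\|_2\le C\eps^{\eta/2}.\]
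Summing along $2^{-k}\eps$ yields $\|\Gamma_\eps(\Psi)-2^{-\alpha}\cL(\phi)\|_2\le C\eps^{\eta/2}$. Finally apply Lemma~\ref{var} to $\Phi-(c_\Phi/c_\Psi)\Psi$, and set $c_*=2^{-\alpha}/c_\Psi$.
\end{proof}

\section{Proof of Propositions~\ref{moments} and \ref{thick}}\label{sec:props}

\subsection{Moments of the Boundary Local Time}

\begin{proof}[Proof of Proposition~\ref{moments}]
Let $B=B(x,r)$, $\cE=\cE_{\Lambda r}^x$ and $Z=Z_{\Lambda r}^x$. By Theorem~\ref{mink} and \eqref{near},
\[\cL(B)\le C\liminf_{\eps\downarrow0}\eps^{-\beta}\int_B\Theta_{z,\eps}\,dz.\]
Use Fatou's lemma, the special Markov property and Proposition~\ref{multi}, with radii $\rho_i=\frac13(r\wedge\min_{j\ne i}|z_i-z_j|)$. After rescaling $B$ to $B_1$ we get
\begin{equation}\label{m1}
\E(\cL(B)^n\mid\cE)\le C^nr^{nd_f}\int_{B_1^n}\prod_{i=1}^n\Big(1\wedge\min_{j\ne i}|z_i-z_j|\Big)^{-\beta}dz.
\end{equation}

Let $g(t)=1\vee(n^{1/d}t)^{-\beta}$, with $g(\infty)=1$ and $\min\emptyset=\infty$. The $i$th factor in \eqref{m1} is at most
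\[n^{\beta/d}\,g\Big(\min_{j<i}|z_i-z_j|\Big)\,g\Big(\min_{j>i}|z_i-z_j|\Big).\]
By Cauchy--Schwarz and symmetry, the integral in \eqref{m1} is at most $n^{n\beta/d}\int\prod_ig(\min_{j<i}|z_i-z_j|)^2dz$. Integrate in the order $z_n,\dots,z_1$. As $2\beta<d$, each integration contributes at most
\[|B_1|+n\int_{|z|\le n^{-1/d}}(n^{1/d}|z|)^{-2\beta}dz\le C.\]
Thus $\E(\cL(B)^n\mid\cE)\le C^nn^{n\beta/d}r^{nd_f}$ for all $n$.

Now $\cL(B)=0$ unless $B$ meets $\pmR$. Apply conditional Cauchy--Schwarz, the last bound with $2n$ in place of $n$, and Lemma~\ref{cond}(b). This gives
\[\E(\cL(B)^n\mid\cE)\le C^nn^{n\beta/d}r^{nd_f}Z^{1/2}e^{-3Z/4}.\]
Take expectations and use \eqref{Zbound}.
\end{proof}

\subsection{Filling an Annulus with Boundary}

We work under the measures $Q_y$ of Section~\ref{sec:prel}, with inner radius $s$. An excursion $W$ \emph{charges} a set $A$ if $I^{G_s}(W)(A)>0$. Recall that $e^{-\lambda_dZ_s}$ is the conditional probability that $L^0=0$. So Lemma~\ref{one}(a) gives, for $\rho>s$ and $|z|\ge2\rho$,
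\begin{equation}\label{charge}
\hat\N_z(W\text{ charges }B_\rho)\le\N_z(L^0=0,\ I(B_\rho)>0)\le C\rho^\beta|z|^{-p}.
\end{equation}
Let $A_\rho=\{\rho/2<|z|<\rho\}$.

\begin{lemma}\label{fill}
There are $c_1,C_1,\delta_0>0$, depending only on $d$, with the following property. Let $\delta\le\delta_0$, $\kappa\le1/10$, $s<\kappa\rho$ and $|y|=\rho/\kappa$. Let $J$ be the sum of $I^{G_s}(W)$ over the subtrees born before $\tau_{\kappa\rho}$. Then
\[Q_y\big(\uM(A_\rho\cap\partial\Supp J)\ge c_1\delta^{-\beta}\rho^{d_f}\big)\ge\exp(-C_1\delta^{-d}).\]
\end{lemma}
\begin{proof}
By scaling take $\rho=1$. Let $v=(\frac12,\dots,\frac12)$. By Theorem~\ref{known}(c) and \eqref{content}, there are an integer $q\ge4$ and a $c_2>0$ such that
\begin{equation}\label{seed}
\N_0\big(\uM(\pmR\cap B(v,1/20))\ge c_2,\ \mR\subset B_{q/2-1}\big)>0.
\end{equation}
We prescribe the behaviour in three consecutive phases, using the Markov property of $Y$ and the independence of subtrees born in disjoint time intervals.

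\emph{Phase 1.} Require that no subtree born before $\tau_2$ charges $B_1$. By \eqref{charge} and \eqref{bessel}, the conditional intensity of such subtrees has bounded mean. By Jensen's inequality the requirement has probability at least $c$.

\emph{Phase 2.} Let $y'=Y_{\tau_2}$. Let $z_1,\dots,z_n$ be the points of $y'+q\delta\mathbb Z^d$ with $B(z_k,q\delta)\subset A_1$, so that $n\ge c\delta^{-d}$ for small $\delta$. Define the targets
\[T_k=B(z_k+\delta v,\delta/10).\]
Choose a walk on the lattice $y'+\delta\mathbb Z^d$, with at most $C\delta^{-d}$ steps, which starts at $y'$, stays in $\{1/8<|z|<3\}$, pauses for one step at each $z_k$, and ends in $\overline B_{1/6}$. For small $\delta$ such a walk is obtained by traversing a spanning tree. Let each step take time $\delta^2$, and interpolate linearly.

Require that $Y$ stay within $\delta/20$ of this path, and within $\delta/40$ of it at the end of each step. The drift of $Y$ is bounded on $\{|z|\ge1/10\}$. By Brownian scaling and Girsanov's theorem, each step succeeds with conditional probability at least $c$. So the requirement has probability at least $\exp(-C\delta^{-d})$.

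Condition on such a path $Y$. It stays at distance at least $\delta/3$ from every target, since the centres of the targets are at distance at least $\delta/2$ from the lattice edges. By \eqref{hit}, the subtrees of this phase which charge $\bigcup_kT_k$ have total intensity at most $C\delta^{-d}$.

Call a subtree $W$ \emph{useful for $k$} if it is born during the pause at $z_k$ and
\[\mR(W)\subset B(z_k,q\delta/2),\qquad\uM(\pmR(W)\cap T_k)\ge c_2\delta^{d_f}.\]
Such an excursion stays away from $\overline B_s$, so neither the truncation nor the weight in $\hat\N$ affects it. It charges $T_k$ and no other target. By \eqref{seed}, translation and scaling, these subtrees have intensity at least $\delta^2\cdot c\delta^{-2}=c$.

Require that there be exactly one useful subtree for each $k$, and that no other subtree of this phase charge a target. This has conditional probability at least $c^n\exp(-C\delta^{-d})\ge\exp(-C'\delta^{-d})$.

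\emph{Phase 3.} Now $1/10<|Y|\le1/5$. By \eqref{bessel}, with probability at least $1/3$ the process $Y$ reaches $\partial B_\kappa$ within unit time and before $\partial B_{1/4}$. Given this, by \eqref{hit}, with probability at least $c$ no subtree of this phase charges $A_1$.

If all the requirements are met, then on each $T_k$ the measure $J$ is the occupation measure of the useful subtree. The targets are separated, so
\[\uM(A_1\cap\partial\Supp J)\ge nc_2\delta^{d_f}\ge c_1\delta^{-\beta}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thick}]
By translation take $x=0$. The bounds below depend on $X_0$ only through its mass and a lower bound on the distance from $0$ to its support. Put $s=\Lambda\eps$, $Z=Z_s$, $N=\log(1/\eps)$ and
\[\kappa=e^{-\sqrt N},\qquad\rho_j=\eps^{1/4}\kappa^{2j}\quad(1\le j\le j_0:=\lfloor\sqrt N/10\rfloor).\]
For small $\eps$ we have $2\eps^{1/2}<\eps^{0.45}\le\rho_j\le\eps^{1/4}$ and $\kappa\rho_j>s$. Define $\delta$ by $C_1\delta^{-d}=\frac14\log N$. Call a measure $m$ \emph{thin} if
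\[\uM(A_{\rho_j}\cap\partial\Supp m)<c_1\delta^{-\beta}\rho_j^{d_f}\quad\text{for all }j\le j_0.\]

We first show that, uniformly in $y\in\Supp(X_0)$,
\begin{equation}\label{thin}
Q_y(\hat I\text{ is thin})\le Ce^{-cN^{1/4}}.
\end{equation}
Let block $j$ consist of the subtrees born between $\tau_{\rho_j/\kappa}$ and $\tau_{\kappa\rho_j}$. These time intervals are consecutive. By Lemma~\ref{fill} and the Markov property, block $j$ satisfies the event of that lemma with conditional probability at least $N^{-1/4}$, given the earlier blocks. So all blocks fail with probability at most $\exp(-j_0N^{-1/4})$.

Next we bound the probability that $A_{\rho_j}$ is charged by an excursion not in block $j$.
\begin{itemize}
\item For the initial excursions it is at most $C\rho_j^\beta\le C\eps^{\beta/4}$, by \eqref{charge}.
\item For earlier subtrees it is at most $C\rho_j^\beta(\rho_j/\kappa)^{-\beta}=C\kappa^\beta$, by \eqref{charge} and \eqref{bessel}.
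\item After $\tau_{\kappa\rho_j}$, the process $Y$ returns to radius $\rho_j/4$ with probability at most $(4\kappa)^\theta$. Until it does, subtrees charging $A_{\rho_j}$ are born at rate at most $C\rho_j^{-2}$, and the remaining time has mean at most $C(\kappa\rho_j)^2$. So later subtrees contribute at most $C\kappa^2$.
\end{itemize}
If block $j$ succeeds and no other excursion charges $A_{\rho_j}$, then $\hat I$ is not thin. Summing the three bounds over $j$ proves \eqref{thin}.

Write $\frac32=\frac14\lambda_d+\frac34c'$, and note that $c'>0$. By Lemma~\ref{cond}(b), H\"older's inequality, Lemma~\ref{spine}, \eqref{thin} and \eqref{Zbound},
\begin{align}\label{t1}
\E_{X_0}(\Theta_{0,\eps};\ I^{G_s}\text{ thin})&\le C\,\E_{X_0}(Ze^{-\lambda_dZ};\ I^{G_s}\text{ thin})^{1/4}\,\E_{X_0}(Ze^{-c'Z})^{3/4}\\
&\le C\eps^\beta e^{-cN^{1/4}}.\nonumber
\end{align}
By Lemma~\ref{cond}(c) and \eqref{Zbound},
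\begin{equation}\label{t2}
\E_{X_0}\big(\Theta_{0,\eps};\ \mR_s\not\subset\overline B(0,\eps^{1/2})\big)\le C\eps^{\beta+13/8}.
\end{equation}

Suppose that $I^{G_s}$ is not thin and $\mR_s\subset\overline B(0,\eps^{1/2})$. Then $I=I^{G_s}$ on every $A_{\rho_j}$. By \eqref{content}, for some $j$,
\[c_M\cL(\overline B(0,\rho_j))\ge c_1\delta^{-\beta}\rho_j^{d_f}=c_1\Big(\frac{\log N}{4C_1}\Big)^{\beta/d}\rho_j^{d_f}\ge c_1(4C_1)^{-\beta/d}h(\rho_j).\]
With $c_0=c_1(4C_1)^{-\beta/d}/c_M$, the proposition follows from \eqref{near}, \eqref{t1} and \eqref{t2}.
\end{proof}

\appendix
\section{Appendix: Measurability}

The infimum defining $\ell$ and the limit defining $D$ may be taken over countable families, so both are Borel. An open ball $U\subset B_1$ meets $\partial_m$ if and only if $m(U)>0$ and $m(U')=0$ for some rational ball $U'\subset U$. Hence $\{m:\partial_m\cap K=\emptyset\}$ is Borel for each compact $K\subset B_1$.

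Since $h$ is continuous, the approximating outer measures of the compact set $\partial_m\cap K$ can be computed from finite covers whose members are finite unions of rational open balls. There are countably many such covers, and each covering event is Borel. So $\cH^h(\partial_m\cap K)$ is Borel, and letting $K\uparrow B_1$ shows that $\cH^h(\partial_m)$ is Borel.

The same description of the boundary shows that $d(x,A\cap\partial\Supp m)$ is jointly measurable in $(x,m)$ for open $A$. By Fubini's theorem and monotonicity in $\eps$, $\uM(A\cap\partial\Supp m)$ is Borel.

\end{document}
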